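\documentclass[leqno,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{\indent\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\indent\sc Lemma}
\newtheorem{corollary}[theorem]{\indent\sc Corollary}
\newtheorem{proposition}[theorem]{\indent\sc Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{\indent\sc Definition}
\newtheorem{example}[theorem]{\indent\sc Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\M}{\mathcal{M}}
\DeclareMathOperator{\Nef}{Nef}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\mult}{mult}

\begin{document}

\title[Nef cones with algebraic boundary]
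{Nef cones bounded by a nonsingular algebraic hypersurface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 14C20; Secondary 14P10, 52A20.}
\keywords{Nef cones, Campana--Peternell theorem, convex semialgebraic sets, Seshadri constants, ridge functions.}

\begin{abstract}
We determine which convex cones bounded by a nonsingular algebraic hypersurface over $\Q$ are nef cones of complex projective manifolds.
They are exactly those whose boundary has no flat point and whose irreducible equation has no zero in the interior.
Our construction also gives a converse to the Campana--Peternell theorem on the algebraicity of the ample cone.
\end{abstract}

\maketitle

\section{Introduction}
This paper concerns the question of which convex cones occur as nef cones of projective manifolds.
The basic general restriction is due to Campana and Peternell \cite{CP}: on a dense open subset, the boundary of a nef cone is locally defined by a polynomial with rational coefficients (see also \cite[\S1.5]{L}).
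Our main result goes in the opposite direction.
It constructs a manifold with a prescribed nef cone, starting from the equations of the cone (Theorem \ref{main}).

The general statement allows corners and linear facets.
Here we describe the case of a nonsingular boundary, where the answer is complete.
Let $\rho\geq2$, and let $C\subset\R^\rho$ be a \emph{proper cone}, that is, a closed convex cone which has interior points and contains no line.
We say that $C$ \emph{is a nef cone} if there are a smooth complex projective variety $Y$ and an isomorphism $\Q^\rho\cong N^1(Y)_\Q$ which identifies $C$ with $\Nef(Y)$.
A smooth point $z$ of $\partial C$ is \emph{flat} if the second fundamental form vanishes on some tangent vector outside $\R z$.

\begin{theorem}\label{smooth}
Let $C\subset\R^\rho$ be a proper cone, and let $h$ be a homogeneous polynomial with rational coefficients, irreducible over $\Q$, such that $h=0$ and $dh\neq0$ on $\partial C\setminus\{0\}$.
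Then $C$ is a nef cone if and only if both of the following hold.
\begin{enumerate}
\item[(i)] $h$ has no zero in the interior of $C$.
\item[(ii)] $\partial C\setminus\{0\}$ has no flat point.
\end{enumerate}
In this case, $Y$ can be chosen with ample canonical bundle.
\end{theorem}

Condition (i) is arithmetic.
For instance, the cone over the disc $x^2+y^2\leq2-\sqrt2$ is a nef cone, and the cone over $x^2+y^2\leq2+\sqrt2$ is not.
Condition (ii) comes from the Hodge index theorem.
The cone over $x^4+x^2y^2+y^4\leq1$ is a nef cone, and the cone over $x^4+y^4\leq1$ is not.
Locally, (i) imposes nothing, and we obtain a converse to the theorem of Campana and Peternell.

\begin{corollary}\label{germ}
Let $h$ be a homogeneous polynomial with rational coefficients, and let $z\in\R^\rho\setminus\{0\}$ be a zero of $h$.
Assume that $dh_z\neq0$ and that the Hessian of $h$ at $z$ is negative on $\ker dh_z\setminus\R z$.
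Then there is a nef cone which coincides with $\{h\geq0\}$ near $z$.
\end{corollary}

The curved nef boundaries known to us from earlier work have equations of special forms.
On surfaces they are quadrics, and round cones occur for every Picard number \cite[\S6]{HHMWW}.
On abelian varieties they are determinantal (see \cite{PS}).
The recent theorem of OpenAI on multipoint Seshadri constants \cite{O2} produces boundary points where the volume of a blow-up at many points vanishes, and Laface and Ugaglia \cite{LU} deduce that such blow-ups have non-polyhedral nef cones.
We know of no earlier result which realizes a general equation, even for $\rho=3$.
We do not classify cones with arbitrary boundary singularities, and we do not control the dimension of $Y$.

The construction has three steps.
First, we realize certain convex polynomials in one variable as nef thresholds on fibrations over $\PP^1$.
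This step uses the interpolation methods of \cite{O1,O2}, as explained in \cite{Br,I2}.
The theorem of \cite{O2} does not suffice, since its number of points depends on the polarization and we need one number for a whole segment of polarizations.
Second, we write a multiple of $h$ as a sum of such convex polynomials, evaluated at affine functions, and we add the thresholds by taking a fiber product.
Third, we remove the superfluous divisor classes.

Section 2 collects facts on nef cones and carries out the third step.
The first step occupies Section 3.
In Section 4, we carry out the second step and prove the main theorem.
The necessity of (i) and (ii) is shown in Section 5, and Section 6 contains examples.

\section{Preliminaries on nef cones}

\subsection{Intersection numbers}
We work over $\CC$.
Let $Y$ be a smooth projective variety.
For an irreducible subvariety $V\subset Y$ of dimension $k>0$, we put $P_V(x)=(x^k\cdot V)$.
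This is a polynomial on $N^1(Y)_\R$ with rational coefficients, and it is positive on the ample cone.
We use the following known results.

\begin{theorem}[\cite{CP}, {\cite[Theorem 2.3.18]{L}}]\label{CP}
Every point of $\partial\Nef(Y)$ is a zero of some $P_V$.
\end{theorem}

\begin{theorem}[Khovanskii, Teissier; see {\cite[\S1.6]{L}}]\label{KT}
The function $P_V^{1/k}$ is concave on $\Nef(Y)$.
If $k\geq2$ and $\xi$ is an ample real class, then so is $(\partial_\xi P_V)^{1/(k-1)}$.
\end{theorem}

The second assertion follows from the first by taking a general hyperplane section of $V$ when $\xi$ is rational, and then by continuity.

\begin{theorem}[{\cite[Theorem B]{ELMNP}}]\label{ord}
Let $D$ be a big $\Q$-divisor on $Y$, and let $x$ be a point of an irreducible curve $\Gamma$ with $D\cdot\Gamma<0$.
Then there is $c>0$ such that $\mult_x\Xi\geq c$ for every effective $\Q$-divisor $\Xi\sim_\Q D$.
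\end{theorem}

\subsection{Linear sections of nef cones}
The next proposition reduces our problem to finding $C$ as a linear section of some nef cone.
The smoothness argument in its proof is that of \cite{AK}.

\begin{proposition}\label{section}
Let $C\subset\R^\rho$ be a proper cone, $X$ a projective scheme, and $L\colon\Q^\rho\to\Pic(X)_\Q$ a linear map, extended to $\R^\rho$ by linearity.
Assume that $L(v)$ is ample for every $v\in\Int C$ and for no $v\in\partial C$.
Then $C$ is the nef cone of a smooth projective variety with ample canonical bundle.
\end{proposition}

\begin{proof}
The class $L(v)$ is nef exactly when $v\in C$.
Indeed, if it were nef for some $v\notin C$, then $L$ would be ample at the point where a segment from $\Int C$ to $v$ crosses $\partial C$.

Choose a basis $a_1,\dots,a_\rho$ of $\Q^\rho$ in $\Int C$ such that each $L(a_i)$ is represented by a very ample line bundle.
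In the lattice spanned by this basis, choose linearly independent vectors $a_{\rho+1},\dots,a_{2\rho}$ which generate a cone containing $C$.
Let $e\geq1$ bound the dimensions of the Zariski tangent spaces of $X$.
Fix integers $M>N>2e$ such that each $L(a_i)$, $i\leq\rho$, embeds $X$ in $\PP^{M-1}$.

The torus with the above character lattice acts on $(\CC^M)^{2\rho}$, with weight $a_i$ on the $i$-th block.
Let $Z$ be the GIT quotient for a general character in the cone generated by $a_1,\dots,a_\rho$.
It is a projective simplicial toric variety with $H^2(Z,\Q)=N^1(Z)_\Q=\Q^\rho$, and it is smooth where the first $\rho$ blocks are nonzero.
The locus $B\subset Z$ where at least one block vanishes has codimension at least $M$.
The locus where the last $\rho$ blocks vanish is $(\PP^{M-1})^\rho$.
We embed $X$ in it diagonally, so that the class $v$ on $Z$ restricts to $L(v)$.

Take a very ample divisor $H$ on $Z$ such that $K_Z+H$ is ample and $\mathcal I_X(H)$ is globally generated.
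Let $Y$ be the zero scheme of $c=\dim Z-N$ general sections of $\mathcal I_X(H)$.
Since $c>\dim B$, we have $Y\cap B=X$ as sets.
By Bertini's theorem, $Y\setminus X$ is smooth of dimension $N$.
At a point of $X$, the differentials of all the sections span a space of dimension at least $\dim Z-e$.
Linear dependence of $c$ of them is therefore a condition of codimension at least $N-e+1>\dim X$.
So $Y$ is also smooth of dimension $N$ along $X$, and $K_Y$ is ample by adjunction.

The set $Z\setminus Y$ is a union of $c$ affine open sets, so its rational cohomology vanishes in degrees $\geq\dim Z+c$.
It has only quotient singularities, and Poincar\'e duality gives $H^i(Z,Y;\Q)=0$ for $i\leq N$.
As $N\geq3$, it follows that $Y$ is connected and $N^1(Y)_\Q=H^2(Y,\Q)=\Q^\rho$.

A class which is nef on $Y$ is nef on $X$, and so lies in $C$.
Conversely, let $v\in C$ and let $\Gamma\subset Y$ be an irreducible curve.
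If $\Gamma\subset X$, then $v\cdot\Gamma\geq0$.
Otherwise $\Gamma\not\subset B$, so $a_i\cdot\Gamma\geq0$ for all $i$, and again $v\cdot\Gamma\geq0$.
\end{proof}

\section{Fibrations over the projective line}

\subsection{Multiplicities of Laurent polynomials}
Let $V\neq0$ be a finite-dimensional space of holomorphic functions on a connected complex manifold $U$.
We denote by $m_r(V)$ the largest $m$ such that, for all $p_1,\dots,p_r\in U$, some nonzero element of $V$ has multiplicity at least $m$ at every $p_i$.
We put $m_r(0)=0$.
The existence of such an element is a rank condition on a matrix of derivatives.
Hence $m_r(V)$ does not change when $U$ is shrunk.
For the same reason, if bases of spaces $V_s$ converge locally uniformly to a basis of $V_0$ as $s\to0$, then
\begin{equation}\label{semi}
m_r(V_s)\leq m_r(V_0)\quad\text{for small }s.
\end{equation}

\begin{definition}
Let $n\geq2$.
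For a bounded set $P\subset\R^n$, let $\M(P)$ be the space of Laurent polynomials with exponents in $P\cap\Z^n$.
For a convex body $P$, we put
\[
\mu_r(P)=\sup\Big\{\frac{m_r(\M(kP+v))}{k}\ \Big|\ k\in\R_{>0},\ v\in\R^n\Big\}.
\]
The \emph{$i$-th compression} of $P$ is the convex body obtained by sliding each chord parallel to the $i$-th axis until its lower end lies on $\{x_i=0\}$.
\end{definition}

The number $\mu_r(P)$ is invariant under translations and under $GL_n(\Z)$.
We write $\Vol$ for $n!$ times the Lebesgue measure, and
$\Delta(c_1,\dots,c_n)=\{x\in\R_{\geq0}^n\mid\sum x_i/c_i\leq1\}$.
The following lemma is known in closely related forms (\cite{Du,I1,O2}).

\begin{lemma}\label{moves}
\textup{(1)} If $P'$ is a compression of $P$, then $\mu_r(P)\leq\mu_r(P')$.

\textup{(2)} If a hyperplane cuts $P$ into convex bodies $P_1$ and $P_2$, then
\[
\mu_{r_1+r_2}(P)\leq\max\{\mu_{r_1}(P_1),\mu_{r_2}(P_2)\}.
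\]

\textup{(3)} $\mu_r(\Delta(w,\dots,w,rw))\leq w$ for $w>0$.
\end{lemma}

\begin{proof}
(1) We treat the first compression.
Suppose that the lattice points of $kP+v$ over $\gamma\in\Z^{n-1}$ have first coordinates $a_\gamma,\dots,b_\gamma$.
The functions $z_1^{a_\gamma}(z_1-1)^jy^\gamma$ with $0\leq j\leq b_\gamma-a_\gamma$ form a basis of $\M(kP+v)$.
Substitute $z_1=1+su$, divide by $s^j$, and let $s\to0$.
The limits $u^jy^\gamma$ have exponents in a translate of $kP'$, and \eqref{semi} applies.

(2) Put $m=m_{r_1+r_2}(\M(kP+v))$ and $V_i=\M(kP_i+v)$.
Suppose that $m>m_{r_i}(V_i)$ for $i=1,2$.
Choose an $r_i$-tuple $\mathbf p_i$ in the torus at which no nonzero element of $V_i$ has multiplicities $\geq m$.
Let $\phi$ be an affine equation of the hyperplane separating the two bodies $kP_i+v$, with $\phi\leq0$ on the first.
For $s>1$, translating $\mathbf p_2$ in the torus shows that there is a nonzero $f_s=\sum c_\gamma z^\gamma\in\M(kP+v)$ with multiplicities $\geq m$ at $\mathbf p_1$, such that $f'_s=\sum c_\gamma s^{\phi(\gamma)}z^\gamma$ has multiplicities $\geq m$ at $\mathbf p_2$.
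Normalize so that the largest coefficient of the pair $(f_s,f_s')$ has modulus one.
As $s\to\infty$, a subsequence converges to a nonzero element of $V_1\oplus V_2$, a contradiction.

(3) After multiplication by a monomial we may assume $v=0$, so that we are dealing with polynomials on $\CC^n$.
Let $f=\sum f_\gamma(z_n)y^\gamma$ have multiplicity $\geq m$ at $r$ distinct points of the last axis.
If $f_\gamma\neq0$, then $r(m-|\gamma|)\leq\deg f_\gamma\leq r(kw-|\gamma|)$.
Thus $m\leq kw$.
\end{proof}

\subsection{Trapezoids}
Let $T(a,b,c)$ be the trapezoid with vertices $(0,0)$, $(c,0)$, $(c,b)$ and $(0,a)$.
Fix a convex body $Q\subset\R^{n-2}$ (a point if $n=2$) and a nonzero affine function $\kappa\geq0$ on $Q$.
For a convex polygon $T$, we put
\[
T_\kappa=\{(p,y)\in\R^2\times Q\mid p\in\kappa(y)T\}.
\]
Part (2) of the next lemma is a version of the reshaping step in \cite{O2}.
We prove both parts by degenerating theta functions, a device from \cite{O1} which shears a polygon by an arbitrary real amount (see also \cite{Br}).

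\begin{lemma}\label{shear}
\textup{(1)} If $a\geq b\geq c>0$, then
\[
\mu_r(T(a,b,c)_\kappa)\leq\mu_r(\Delta(c/2,\,2a+2b)_\kappa).
\]

\textup{(2)} If $a,c\geq4w>0$, then $\mu_r(\Delta(c,a)_\kappa)\leq\mu_r(\Delta(w,ac/w)_\kappa)$.
\end{lemma}

\begin{proof}
\emph{An elliptic curve.}
For $0<q<1$ and $0<\alpha<2$, put
\[
\theta_\alpha(\zeta)=\sum_{l\in\Z}q^{l(l-1+\alpha)}\zeta^{2l}.
\]
Then $\theta_\alpha(q\zeta)=q^{-\alpha}\zeta^{-2}\theta_\alpha(\zeta)$, and $\theta_\alpha\to1$ locally uniformly on $\CC^*$ as $q\to0$.
On $E=\CC^*/q^{\Z}$, the divisor of $\theta_\alpha$ consists of the two points $\pm\sqrt{-1}\,q^{-\alpha/2}$.
Fix $\alpha_1,\alpha_2\in(0,2)$ with $\alpha_1-\alpha_2\notin\Z$.
The corresponding divisors $D_1,D_2$ are disjoint and not linearly equivalent.
So functions $z_1,z_2$ with these polar divisors map $E$ birationally onto a curve of bidegree $(2,2)$ in $\PP^1\times\PP^1$ which avoids $(\infty,\infty)$.
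Its irreducible equation $g(z_1,z_2)$ contains the monomial $z_1^2z_2^2$.

For integers $A,B\geq0$, we claim that a basis of $H^0(E,AD_1+BD_2)$ converges, as $q\to0$, to linearly independent Laurent polynomials in $\zeta$ whose exponents $l$ satisfy
\begin{equation}\label{range}
-\alpha_1A-\alpha_2B\leq l\leq(2-\alpha_1)A+(2-\alpha_2)B.
\end{equation}
Write this interval as $[o,o+\delta]$, where $\delta=2A+2B$.
The case $\delta=0$ is trivial.
Otherwise, multiplication by $\theta_{\alpha_1}^A\theta_{\alpha_2}^B$ identifies our space with that of the series $\sum c_l\zeta^l$ satisfying $c_{l+\delta}=q^{l-o}c_l$.
For each integer $l\in[o,o+\delta)$, take the series supported in $l+\delta\Z$ with $c_l=1$.
It tends to $\zeta^l$ if $l>o$, and to $\zeta^o+\zeta^{o+\delta}$ if $l=o$.
This proves the claim.

\emph{Degeneration.}
Put $b=0$ in case (2), and in both cases put $T=T(a,b,c)$ and $\nu=(a-b)/c$.
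Let $f=g^jf_0$ be a nonzero polynomial with exponents in $tT$, where $t\geq0$ and $f_0$ is a polynomial.
Considering the degree in $z_1$ and the degree with weights $(\nu,1)$, we get
\[
\deg_{z_2}f_0\leq B:=ta-(2+2\nu)j,\qquad
\deg_{z_1}f_0\leq A:=\begin{cases}tc-2j&\text{in case (1)},\\ B/\nu&\text{in case (2)}.\end{cases}
\]
In particular $f_0|_E\in H^0(E,\lfloor A\rfloor D_1+\lfloor B\rfloor D_2)$ and $0\leq j\leq tJ$, where $J=c/2$ in case (1) and $J=ac/(2a+2c)$ in case (2).

After multiplication by a monomial in $z_1,z_2$, the space $\M(kT_\kappa+v)$ is contained in $\bigoplus_\gamma\M(t_\gamma T)y^\gamma$.
Here $v'$ is the projection of $v$ to $\R^{n-2}$, $\gamma$ runs over the lattice points of $kQ+v'$, and $t_\gamma=k\kappa((\gamma-v')/k)$.
Choose a basis of each $\M(t_\gamma T)$ adapted to the filtration by powers of $g$.
Near a general point of $\{g=0\}$, extend $\zeta$ so that $(g,\zeta)$ are local coordinates.
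Substitute $g=su$, divide each basis element $g^jf_0y^\gamma$ by $s^j$, and let $s\to0$.
The limits $u^jf_0|_E(\zeta)y^\gamma$ are linearly independent and lie in
\[
\bigoplus_{j,\gamma}u^jH^0(E,\lfloor A\rfloor D_1+\lfloor B\rfloor D_2)\,y^\gamma .
\]
Now let $q\to0$ in this space.
The interval \eqref{range} grows with $A$ and $B$, so we may drop the integer parts.
Applying \eqref{semi} twice, we obtain $\mu_r(T_\kappa)\leq\mu_r(T'_\kappa)$, where $T'$ is the set of $(j,l)\in[0,J]\times\R$ satisfying \eqref{range} for $t=1$.

\emph{Choice of the shear.}
The vertical sides of $T'$ have lengths $\delta_0=2a+2c$ and $\delta_1$, where $\delta_1=2b-2c$ in case (1) and $\delta_1=0$ in case (2).
The coefficients of $j$ in $A$ and $B$ are at most $-2$.
Hence the slope of the lower side of $T'$ takes every value in $(0,8)$ for admissible $\alpha_1,\alpha_2$.
After an integral shear, it takes any real value we like.
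We let the lower side rise by $\delta_0$ in case (1), and by $ac/w\geq\delta_0$ in case (2).

In case (1), the polygon now has a horizontal diagonal or is a triangle, and in case (2) it is a triangle.
So its first compression is a triangle with a vertical side.
This side has length $\delta_0+\delta_1=2a+2b$ in case (1) and $ac/w$ in case (2).
The width is $J=c/2$ in case (1) and $J\delta_0w/(ac)=w$ in case (2).
The second compression gives the required right triangle, and we conclude by Lemma \ref{moves} (1).
\end{proof}

From now on we fix $w>0$.
We call a convex body $P$ \emph{full} if $\Vol(P)=rw^n$ for an integer $r$ and $\mu_r(P)\leq w$.
By Lemma \ref{moves}, $P$ is full if it has a full compression, or if a hyperplane cuts it into two full bodies.

\begin{lemma}\label{pieces}
For each $i$, let $v_i\in\R^n$ be a point whose $i$-th coordinate $c_i$ is at least $4w$ and whose later coordinates vanish.
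Let $P$ be one of the bodies
\[
\conv(0,v_1,\dots,v_n),\qquad\conv(T(a,b,c)\times\{0\},v_3,\dots,v_n),
\]
where $a,b\geq c\geq8w$.
If $\Vol(P)\in w^n\Z$, then $P$ is full.
\end{lemma}

\begin{proof}
The compressions for $i=1,\dots,n$, in this order, turn the first body into $\Delta(c_1,\dots,c_n)$.
Lemma \ref{shear} (2) replaces $(c_1,c_2)$ by $(w,c_1c_2/w)$, and $c_1c_2/w\geq4w$.
Continuing with the next pair, we arrive at $\Delta(w,\dots,w,rw)$, which is full by Lemma \ref{moves} (3).

For the second body, we may assume $a\geq b$ after a reflection.
Its projection to $\R^{n-2}$ is a simplex $Q$ with a vertex at $0$.
Let $\kappa$ be the barycentric coordinate of this vertex.
The first two compressions turn $P$ into $T(a,b,c)_\kappa$.
Lemma \ref{shear} (1) replaces this by a body of the first kind with the same volume.
\end{proof}

\subsection{A family of polytopes}
Put $m=n-1$.
Let $\Sigma\subset\R^m$ be a unimodular simplex with vertices $e_0,\dots,e_m$, and let $\sigma$ be an affine function with values $0$ or $1$ at the vertices.
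For a concave function $f\geq0$ on a simplex $S\subset\Sigma$, we write
\[
[S,f]=\{(y,u)\in S\times\R\mid0\leq u\leq f(y)\}.
\]
If $f$ is affine, then $\Vol[S,f]$ equals $|S|$ times the sum of the values of $f$ at the vertices, where $|S|$ is the volume of $S$ normalized by $|\Sigma|=1$.

We shall cut a polytope into the pieces of Lemma \ref{pieces}.
A trapezoid has two free heights but only one volume condition, and this lets us make all the volumes multiples of $w^n$.

\begin{proposition}\label{polytope}
Assume that $8w\leq\varepsilon\leq\lambda\leq1-\varepsilon$ and $t\geq5m+2$.
If the body $[\Sigma,\,t-(\sigma-\lambda)_+]$ has volume in $w^n\Z$, then it is full.
\end{proposition}

\begin{proof}
We say that $(S,f)$ has \emph{level} $k$ if $\Vol[S,f]\in w^n\Z$, the function $f+(\sigma-\lambda)_+$ is affine, and the following hold for some numbering of the $e_i$ and of the vertices $v_i$ of $S$.
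\begin{itemize}
\item For $i\leq k$, we have $v_i=e_i$ and $f(v_i)\geq5k+1$.
\item For $i>k$, we have $v_i=c_ie_i+(1-c_i)e_{j(i)}$ with $j(i)<i$ and $\varepsilon\leq c_i\leq1$, and $f(v_i)=0$.
\item Either $f$ is affine, or $\sigma(v_i)=\lambda$ for all $i>k$.
\end{itemize}
The given pair has level $m$.
We show by induction on $k$ that $[S,f]$ is full.
If $k=0$, then $f$ is affine in either case, and $[S,f]$ is a simplex as in Lemma \ref{pieces}.

Let $k\geq1$.
Then $|S|\geq\varepsilon^{m-1}$, and we are free to permute $e_0,\dots,e_k$.
For $\varepsilon\leq\theta\leq1$, put $p=\theta e_k+(1-\theta)e_0$, and let $S'$ be obtained from $S$ by replacing $e_k$ with $p$.
Let $\ell$ be an affine function which is at least $1$ at $e_0$ and $p$, and vanishes at the other vertices of $S'$.
Then
\begin{equation}\label{star}
[S',\ell]\text{ is full, provided that its volume lies in }w^n\Z.
\end{equation}
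Indeed, take $e_0$ as the origin and the $e_i-e_0$ as a basis, and order the coordinates as $(y_k,u,y_1,\dots,y_{k-1},y_{k+1},\dots,y_m)$.
Then $[S',\ell]$ is a body of the second kind in Lemma \ref{pieces}, with $c=\theta$.

Next we claim that $[S',f']$ is full for every function $f'$ with the following properties.
The volume lies in $w^n\Z$, and $f'+(\sigma-\lambda)_+$ is affine.
The function $f'$ vanishes at $v_i$ for $i>k$, and is at least $5k-2$ at the other vertices of $S'$.
Finally, either $f'$ is affine, or $\sigma=\lambda$ at $p$ and at all $v_i$ with $i>k$.
To see this, take $\ell$ as in \eqref{star} with $\ell(p)=f'(p)$ and $\ell(e_0)\in[1,2]$.
The volume condition can be met because $|S'|\geq w^n$.
By concavity $\ell\leq f'$.
The graph of $\ell$ cuts $[S',f']$ into $[S',\ell]$ and a body whose compression is $[S',f'-\ell]$.
The pair $(S',f'-\ell)$ has level $k-1$, so the claim follows.

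If $f$ is affine, the claim with $\theta=1$ finishes the proof.
Otherwise $\sigma-\lambda$ changes sign on $S$, and we may assume that it has opposite signs at $e_0$ and $e_k$.
Choose $p$ with $\sigma(p)=\lambda$, so that $\theta\in\{\lambda,1-\lambda\}$.
A hyperplane cuts $S$ into $S'$ and the simplex $S''$ obtained by replacing $e_0$ with $p$.
Let $\ell$ be the affine function with values $a$ and $b$ at $e_0$ and $e_k$, and $0$ at the other vertices of $S$.
Then
\[
\Vol[S,\ell]=|S|(a+b),\qquad
\Vol[S',\ell]=\theta|S|\big((a+b)+(1-\theta)(a-b)\big).
\]
We have $\theta(1-\theta)|S|\geq\varepsilon^n\geq w^n$.
So we can choose first $a+b\in[4,5]$ and then $a-b\in[0,1]$ such that $\Vol[S,\ell]$ and $\Vol[S',f-\ell]$ lie in $w^n\Z$.
Then $\Vol[S'',f-\ell]$ lies there too, and $1\leq a,b\leq3$.
The body $[S,\ell]$ is full by \eqref{star} for $\theta=1$.
The bodies $[S',f-\ell]$ and $[S'',f-\ell]$ are full by the claim, with $e_0$ and $e_k$ exchanged for the latter.
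Hence $[S,f-\ell]$ is full, and so is $[S,f]$.
\end{proof}

\subsection{Polynomial nef thresholds}
For a scheme over $\PP^1$, we denote by $F$ the pull-back of $\mathcal O_{\PP^1}(1)$.

\begin{proposition}\label{block}
Let $a,b\geq0$ be integers, and let $I\subset(0,1)$ be compact.
There exist a smooth projective variety $W$ with a surjection onto $\PP^1$, classes $D,D'\in\Pic(W)_\Q$, and a polynomial $\tau\in\Q[\lambda]$ such that the following hold.
\begin{enumerate}
\item $\tau''$ is a positive multiple of $\lambda^a(1-\lambda)^b$.
\item For every $\lambda\in I$, the class $N=D+\lambda D'+\tau(\lambda)F$ is nef, is ample over $\PP^1$, and satisfies $N^{\dim W}=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume $I=[\varepsilon,1-\varepsilon]$ with $\varepsilon<1/2$ rational.
Put $w=\varepsilon/8$, $m=a+b+1$ and $n=m+1$.
Let $W_0$ be the blow-up of $\PP^m\times\PP^1$ along $\PP^a\times\{\infty\}$, with exceptional divisor $E$, and let $H$ be the pull-back of $\mathcal O_{\PP^m}(1)$.
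The class $L=H+tF-(1-\lambda)E$ is ample for $0<\lambda<1<t$.
The variety $W_0$ is toric, and the polytope of $L$ is $[\Sigma,t-(\sigma-\lambda)_+]$, where $\sigma$ equals $1$ at exactly $a+1$ vertices.
Thus $L^n=n(t-\beta(\lambda))$, where $\beta(\lambda)$ is the mean of $(\sigma-\lambda)_+$ over $\Sigma$.
The second derivative of $\beta$ is the density of $\sigma$, so
\[
\beta''(\lambda)=\frac{m!}{a!\,b!}\lambda^a(1-\lambda)^b,\qquad\beta(1)=\beta'(1)=0.
\]
Fix an integer $r$ with $rw^n/n\geq5m+2$.
Put $\tau=\beta+rw^n/n$ and $t=\tau(\lambda)$, so that $L^n=rw^n$ for every $\lambda\in I$.

Let $W$ be the blow-up of $W_0$ at $r$ very general points, with exceptional divisor $G=G_1+\dots+G_r$.
The class $N=L-wG$ has the required form, and $N^n=0$.
It is ample over $\PP^1$, because $w<1$ and the points lie in distinct smooth fibers.

It remains to prove nefness, and we may assume that $\lambda$ is rational.
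By Proposition \ref{polytope} and the choice of the points, $H^0(W,kL-jG)=0$ whenever $kL$ is integral and $j>kw$.
Here we use that there are only countably many triples $(\lambda,k,j)$.

Suppose that $N\cdot\Gamma<0$ for an irreducible curve $\Gamma$.
Then $\Gamma$ meets $G$ at a point $x$, and $(L-sG)\cdot\Gamma<0$ for some rational $s\in(0,w)$.
The divisor $L-sG$ is big, since $L^n>rs^n$.
Take $c\in(0,s]$ for this divisor as in Theorem \ref{ord}.
Let $j\geq ks$ and $\Xi\in|kL-jG|$.
Adding to $(s/j)\Xi$ an effective $\Q$-divisor equivalent to $(1-ks/j)L$ which avoids $x$, we get a divisor equivalent to $L-sG$.
Hence $\mult_x\Xi\geq ck$.
So the image of
\[
H^0(W,kL-jG)\longrightarrow\bigoplus_{i=1}^rH^0(G_i,\mathcal O_{\PP^{n-1}}(j))
\]
has codimension at least $(ck)^{n-1}/(n-1)!$ for $j\geq ks$.
The dimensions of these images for $0\leq j\leq kw$ add up to $h^0(W,kL)$.
Letting $k\to\infty$ gives $L^n\leq rw^n-n(w-s)c^{n-1}$, a contradiction.
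\end{proof}

\section{Construction of manifolds with a given nef cone}
The curvature condition in the following definition is the homogeneous form of the strict quasi-concavity used by Helton and Nie \cite{HN} for semidefinite representations.

\begin{definition}
A homogeneous polynomial $h$ is \emph{strongly curved} at a zero $z\neq0$ if $dh_z\neq0$ and the Hessian of $h$ at $z$ is negative on $\ker dh_z\setminus\R z$.
\end{definition}

\begin{theorem}\label{main}
Let $C\subset\R^\rho$ be a proper cone.
Let $h_1,\dots,h_s$ be homogeneous polynomials with rational coefficients which are positive on $\Int C$ and whose product vanishes on $\partial C$.
Assume that each $h_i$ is linear, or is strongly curved at all its zeros in $C\setminus\{0\}$.
Then $C$ is the nef cone of a smooth projective variety with ample canonical bundle.
\end{theorem}

We need some lemmas before the proof.
Choose rational coordinates $(x_0,x)\in\R\times\R^d$, $d=\rho-1$, such that $x_0>0$ on $C\setminus\{0\}$.
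Then $K=\{x\mid(1,x)\in C\}$ is a convex body.
We fix a nonlinear $h_i$ and put $h(x)=h_i(1,x)$.
Thus $h\geq0$ on $K$.
At each zero of $h$ in $K$, we have $dh\neq0$, and $\Hess h$ is negative definite on $\ker dh$.

\begin{lemma}\label{positive}
Let $\Lambda$ be a real distribution supported in $K$.
Assume that $h\Lambda\geq0$ and that $\Lambda(e^{\langle\xi,x\rangle})\geq0$ for all $\xi\in\R^d$.
Then $\Lambda\geq0$.
\end{lemma}

\begin{proof}
We only have to work near a zero of $h$ in $K$.
Choose affine coordinates $(x',x_d)$ centered there such that, on a neighborhood $U$ of $0$, the function $h$ is a positive smooth multiple of
\[
t=x_d-\gamma(x'),\qquad\gamma(0)=0,\quad\nabla\gamma(0)=0,\quad\Hess\gamma>0.
\]
By convexity, $x_d>0$ on $K\setminus\{0\}$.
Take $\chi\in C_c^\infty(U)$ with $\chi\geq0$ and $\chi=1$ near $0$.
Put $\Lambda'=\chi\Lambda$.
Then $\nu=t\Lambda'$ is a positive measure supported in $\{t\geq0\}$.

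Consider the affine functions $\ell_y(x)=x_d-\gamma(y)-\langle\nabla\gamma(y),x'-y\rangle$.
If $y$ lies in a small ball $\Omega$ around $0\in\R^{d-1}$, they are bounded below by a positive constant near the support of $(1-\chi)\Lambda$.
For $0\leq\psi\in C_c^\infty(\Omega)$ and $s>0$, put
\[
\Phi_s(x)=\Big(\frac{s}{2\pi}\Big)^{(d-1)/2}\int\psi(y)\sqrt{\det\Hess\gamma(y)}\;e^{-s\ell_y(x)}\,dy.
\]
(If $d=1$, then $\psi$ is a constant and $\Phi_s=\psi e^{-st}$.)
We have $\Lambda(\Phi_s)\geq0$ by assumption, and $\Lambda((1-\chi)\Phi_s)\to0$ as $s\to\infty$.

On $U$ we can write $\ell_y(x)=t+\frac12\langle Q(x',y)(x'-y),x'-y\rangle$.
Here $Q$ is smooth and uniformly positive definite, and $Q(y,y)=\Hess\gamma(y)$.
Hence $\Phi_s=e^{-st}\psi_s(x')$ with $\psi_s\geq0$.
The substitution $y=x'+\eta/\sqrt s$ and dominated convergence show that $\psi_s\to\psi$ locally uniformly with all derivatives.
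Now
\[
\Lambda'(\Phi_s)=\Lambda'(\psi_s)-\int\psi_s\,\frac{1-e^{-st}}{t}\,d\nu .
\]
By Fatou's lemma, $\nu$ has no mass on $\{t=0,\ x'\in\Omega\}$, and $\int\psi t^{-1}d\nu\leq\Lambda'(\psi)$ for every $\psi$ as above.

Let $\varphi\geq0$ be a test function supported near $0$, and take $\psi(x')=\varphi(x',\gamma(x'))$.
Then $(\varphi-\psi)/t$ is smooth, and
\[
\Lambda(\varphi)=\Lambda'(\psi)+\int\frac{\varphi-\psi}{t}\,d\nu\geq\int\frac{\varphi}{t}\,d\nu\geq0.\qedhere
\]
\end{proof}

Let $\mathcal E\subset\R[x]$ be the convex cone generated by the polynomials $p(\langle\xi,x\rangle)$, where $\xi\in\R^d$, $p\in\R[t]$, and $p''\geq0$ on the interval $\langle\xi,K\rangle$.

\begin{lemma}\label{real}
There are $f\in\mathcal E$ and $g\in\R[x]$, with $g\geq0$ on $K$, such that $|x|^2+f+gh=0$.
\end{lemma}

\begin{proof}
Let $p$ be any real polynomial in one variable, and let $c$ be the maximum of $|p''|$ on $\langle\xi,K\rangle$.
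Since $|\xi|^2|x|^2-\langle\xi,x\rangle^2$ is a sum of squares of linear forms,
\begin{equation}\label{unit}
\tfrac12c\,|\xi|^2|x|^2\pm p(\langle\xi,x\rangle)\in\mathcal E.
\end{equation}
The powers of linear forms span $\R[x]$.
So every polynomial belongs to $\mathcal E$ after adding a large multiple of $|x|^2$.

Suppose that the lemma fails.
Then $-|x|^2$ is outside the convex cone of all $f+gh$ as in the statement.
By the extension theorem of M.~Riesz, there is a linear functional $\Lambda$ on $\R[x]$ which is nonnegative on this cone and satisfies $\Lambda(|x|^2)=1$.
By \eqref{unit},
\begin{equation}\label{bound}
|\Lambda(p(\langle\xi,x\rangle))|\leq\tfrac12|\xi|^2\max_{\langle\xi,K\rangle}|p''|.
\end{equation}
In particular $\Lambda(1)=0$.

We show that $\Lambda$ is a distribution supported in $K$.
By \eqref{bound} and polarization, there is $R>0$ with $|\Lambda(\langle\xi,x\rangle^k)|\leq R^k|\xi|^k$ for all $k$ and all $\xi\in\CC^d$.
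Thus
\[
\widehat\Lambda(\xi)=\sum_{k\geq0}\frac{(-\sqrt{-1})^k}{k!}\Lambda(\langle\xi,x\rangle^k)
\]
is entire of exponential type.
Applying \eqref{bound} to the Taylor polynomials of the sine and cosine, we get $|\widehat\Lambda(\xi)|\leq|\xi|^2$ on $\R^d$.
The Paley--Wiener--Schwartz theorem \cite[Chapter VII]{Sc} says that an entire function of exponential type with polynomial growth on $\R^d$ is the Fourier transform of a compactly supported distribution.
This distribution extends $\Lambda$, and we denote it by the same letter.
By approximation, \eqref{bound} holds for all smooth $p$.

For the support, we use an argument familiar from the Radon transform (cf.\ \cite{St}).
Fix $\xi\neq0$ and $\psi\in C_c^\infty(\R)$ supported strictly to the right of $\langle\xi,K\rangle$.
For a multi-index $\alpha$, let $p$ be the $|\alpha|$-fold primitive of $\psi$ which vanishes near $-\infty$.
By \eqref{bound}, $\Lambda(p(\langle\eta,x\rangle))=0$ for all $\eta$ near $\xi$.
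Differentiating in $\eta$ gives $\Lambda(x^\alpha\psi(\langle\xi,x\rangle))=0$.
So all the moments of the compactly supported distribution $\psi(\langle\xi,x\rangle)\Lambda$ vanish, and it is zero.
Since $K$ is convex, $\Lambda$ is supported in $K$.

Approximation by polynomials now shows that $\Lambda$ satisfies the assumptions of Lemma \ref{positive}.
Hence it is a positive measure.
This is incompatible with $\Lambda(1)=0$ and $\Lambda(|x|^2)=1$.
\end{proof}

\begin{lemma}\label{ridge}
There is an identity
\[
-g(x)h(x)=\sum_jp_j(\lambda_j(x))
\]
with finitely many terms and with rational coefficients throughout.
Here $g$ is a polynomial which is positive on $K$, each $\lambda_j$ is an affine function with $\lambda_j(K)\subset(0,1)$, and each $p_j$ is a polynomial with $p_j''>0$ on $[0,1]$.
\end{lemma}

\begin{proof}
Write $f=\sum p_j(\langle\xi_j,x\rangle)$ in Lemma \ref{real}.
Keeping the degrees bounded, perturb $p_j$, $\xi_j$ and $g$ to rational data with $p_j''>0$ on $\langle\xi_j,K\rangle$ and $g>0$ on $K$.
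Then
\[
-gh=\sum_jp_j(\langle\xi_j,x\rangle)+|x|^2+R,
\]
where $R\in\Q[x]$ has bounded degree and is as small as we please.
Fix in advance a basis of the polynomials of that degree which consists of powers $\langle\eta_k,x\rangle^{n_k}$ with $\eta_k\in\Q^d$.
Fix also a rational $\delta>0$ such that $|x|^2-\delta\sum\langle\eta_k,x\rangle^2$ is positive definite.
This form is a positive rational combination of squares of rational linear forms.
If $R=\sum r_k\langle\eta_k,x\rangle^{n_k}$ is small, then $\delta t^2+r_kt^{n_k}$ has positive second derivative on $\langle\eta_k,K\rangle$.
So $|x|^2+R$ is a sum of terms of the same kind as the others.
Finally, enlarge each interval slightly to one with rational ends, and rescale it to $[0,1]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
A rational polynomial which is positive on $[0,1]$ is a positive rational combination of polynomials $t^a(1-t)^b$, by the classical theorem of Bernstein and Hausdorff.
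We apply this to each $p_j''$ in Lemma \ref{ridge}.
After renumbering, we obtain
\[
g(x)h(x)=\ell(x)-\sum_{j=1}^Jc_j\tau_j(\lambda_j(x)).
\]
Here $\ell$ is a rational affine function, $c_j\in\Q_{>0}$, and $(W_j,D_j,D_j',\tau_j)$ is given by Proposition \ref{block} for $I=\lambda_j(K)$.

On the fiber product $X=W_1\times_{\PP^1}\dots\times_{\PP^1}W_J$, consider the class
\[
L(x)=\sum_jc_j\big(D_j+\lambda_j(x)D_j'\big)+\ell(x)F,
\]
which is an affine function of $x$ with rational coefficients.
(For nef cones of fiber products over curves in general, see \cite{GLW}.)
For $x\in K$, we have
\[
L(x)=\sum_jc_jN_j+g(x)h(x)F,
\]
where $N_j$ is the class of Proposition \ref{block} at $\lambda=\lambda_j(x)$.
The class $\sum c_jN_j$ is nef and is ample over $\PP^1$.
It becomes ample after adding a large multiple of $F$, and hence, by convexity, after adding any positive multiple.
So $L(x)$ is ample if $h(x)>0$.

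Suppose that $h(x)=0$.
The scheme $X$ has a component of dimension $k\geq1+\sum(\dim W_j-1)$.
Each monomial in the expansion of $(\sum c_jN_j)^k$ contains a factor $N_j^{\dim W_j}$, and so has degree zero on this component.
Thus $L(x)$ is not ample.

Extending $L$ linearly to $\R^\rho$, we have found for each nonlinear $h_i$ a projective scheme $X_i$ and a rational linear map $L_i$ with the following property: for $v\in C$, the class $L_i(v)$ is ample if and only if $h_i(v)>0$.
For a linear $h_i$, the same holds with $X_i=\PP^1$ and $L_i(v)=h_i(v)F$.
The sum of the pull-backs of the $L_i$ to $\prod X_i$ satisfies the assumption of Proposition \ref{section}, which proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{germ}]
Let $C_0$ be a sufficiently narrow rational simplicial cone containing $z$ in its interior.
Then $h$ is strongly curved at all its zeros in $C_0\setminus\{0\}$, and $C=C_0\cap\{h\geq0\}$ is a proper cone.
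Apply Theorem \ref{main} to $h$ and the linear forms defining $C_0$.
\end{proof}

\section{Properties of the boundary of a nef cone}
In this section, $C=\Nef(Y)\subset\R^\rho$ is a nef cone.

\subsection{Equations of the boundary}
The first restriction is a direct consequence of the work of Campana and Peternell.

\begin{proposition}\label{arith}
Let $U$ be a nonempty open subset of $\partial C$.
Then some $P_V$ vanishes on a nonempty open subset of $U$.
If a polynomial $h$ which is irreducible over $\Q$ vanishes on $U$, then $h$ has no zero in $\Int C$.
\end{proposition}

\begin{proof}
There are only countably many polynomials $P_V$, so the first assertion follows from Theorem \ref{CP} and Baire's theorem.
The common real zeros of $h$ and $P_V$ then form a set of dimension $\rho-1$.
So these polynomials are not coprime, and $h$ divides $P_V$.
The latter is positive on $\Int C$.
\end{proof}

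\subsection{Flat points}

\begin{proposition}\label{flat}
If $\partial C\setminus\{0\}$ is a real analytic hypersurface, then it has no flat point.
\end{proposition}

\begin{proof}
We may assume $\rho\geq3$.
Then the hypersurface is connected.
By Proposition \ref{arith}, some $P=P_V$, of degree $k$ say, vanishes on all of it.

Suppose that the second fundamental form at $z$ vanishes on a tangent vector $v\notin\R z$, and fix $a\in\Int C$.
For small $x,y\in\R$, the class $z+xv+ya$ is ample if and only if $y>\gamma(x)$.
Here $\gamma$ is convex and analytic, and it vanishes to order at least three at $0$.
If $\gamma$ were zero, then $\partial C$ would contain the line $z+\R v$ by analyticity, which is impossible.
So $\gamma(x)=cx^e+O(x^{e+1})$, where $c>0$ and $e\geq4$ is even.

For a suitable integer $N$, the limit
\[
P_0(s,x,y)=\lim_{\varepsilon\to0^+}\varepsilon^{-N}P(sz+\varepsilon xv+\varepsilon^eya)
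\]
is a nonzero form of degree $k$.
It involves only monomials $s^ix^jy^l$ with $j+el=N$, and $P_0(1,x,cx^e)=0$ identically.
Let $\Omega$ be the open convex cone $\{s>0,\ ys^{e-1}>cx^e\}$.
For each point of $\Omega$, the class $sz+\varepsilon xv+\varepsilon^eya$ is ample when $\varepsilon$ is small.
So Theorem \ref{KT} passes to the limit.
That is, $P_0$ and $\partial_\xi P_0$, for $\xi\in\Omega$, are nonnegative on $\Omega$, and their roots of orders $k$ and $k-1$ are concave there.

A nonnegative concave function on an open convex set is either zero or everywhere positive.
Hence $P_0(1,0,1)>0$.
It follows that $e$ divides $N$, and so divides every exponent of $x$ in $P_0$.
Since $P_0(1,x,cx^e)=0$, some such exponent is positive.
Let $j$ be the smallest positive one.
Take $\xi=(1,\delta,1)\in\Omega$ with $\delta\neq0$.
Then
\[
(\partial_\xi P_0)(1,x,1)=b_0+b_1x^{j-1}+O(x^j),\qquad b_1\neq0,
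\]
and $b_0>0$ by the same remark on concave functions.
The exponent $j-1$ is odd and at least three.
So the $(k-1)$-th root of this function has a critical point at $x=0$ which is not a maximum.
This contradicts its concavity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{smooth}]
Near each of its points, $\partial C\setminus\{0\}$ coincides with the analytic hypersurface $\{h=0\}$, by invariance of domain.
So (i) and (ii) are necessary by Propositions \ref{arith} and \ref{flat}.
Conversely, assume (i) and (ii), and choose the sign so that $h>0$ on $\Int C$.
By convexity, the Hessian of $h$ is negative semidefinite on the tangent spaces of $\partial C\setminus\{0\}$.
By (ii), $h$ is strongly curved there, and Theorem \ref{main} applies.
\end{proof}

\section{Some examples}

\begin{example}
For $\rho=2$, our results describe all nef cones.
In suitable rational coordinates, a proper cone is generated by $(1,\alpha)$ and $(1,\beta)$ with $\alpha<\beta$.
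It is a nef cone if and only if $\alpha$ and $\beta$ are algebraic and neither has a conjugate in the open interval $(\alpha,\beta)$.
Necessity follows from Proposition \ref{arith}.
For sufficiency, apply Theorem \ref{main} to the homogenized minimal polynomials, with suitable signs.
\end{example}

\begin{example}
For $\alpha>0$, consider the circular cone
\[
C_\alpha=\{x_0\geq0,\ x_1^2+x_2^2\leq\alpha x_0^2\}.
\]
If it is a nef cone, then $\alpha$ is algebraic by Proposition \ref{arith}.
For algebraic $\alpha$, the irreducible equation of the boundary over $\Q$ is the product of the forms $\alpha'x_0^2-x_1^2-x_2^2$ over the conjugates $\alpha'$ of $\alpha$.
By Theorem \ref{smooth}, $C_\alpha$ is then a nef cone exactly when $\alpha$ is the smallest positive root of its minimal polynomial.
All the cones $C_\alpha$ are isomorphic over $\R$, so the answer depends on the rational structure.
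\end{example}

\begin{example}
For a rational number $t\in[0,6]$, put
\[
q_t=x_1^4+tx_1^2x_2^2+x_2^4,\qquad C_t=\{x_0\geq0,\ q_t\leq x_0^4\}.
\]
We have
\[
\det\Hess q_t=24t(x_1^2-x_2^2)^2+12(6-t)(2+t)x_1^2x_2^2.
\]
So $C_t$ is a proper cone with analytic boundary, and it has flat points only for $t=0$ and $t=6$.
By Theorem \ref{main} and Proposition \ref{flat}, $C_t$ is a nef cone if and only if $0<t<6$.

For $t\neq2$, the quartic $x_0^4-q_t$ is irreducible over $\R$, and it has non-real zeros on the lines through $[1:0:0]$.
Hence $C_t$ cannot be defined by the semipositivity of a Hermitian matrix of linear forms.
In particular, these nef cones are not linear sections of the nef cone of any abelian variety.
\end{example}

\end{document}
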